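\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{main}{Main Theorem}
\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}
\newtheorem{conj}{Conjecture}
\newtheorem*{cor}{Corollary}
\newtheorem{propa}{Proposition}
\renewcommand{\thepropa}{A.\arabic{propa}}
\newtheorem{propb}{Proposition}
\renewcommand{\thepropb}{B.\arabic{propb}}
\newtheorem{lema}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}
\newtheorem{ques}[lema]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\PH}{\mathrm{PH}^1}
\newcommand{\Hc}{\check H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}

\title[Accessibility is an open property]{Accessibility is an open property of partially hyperbolic diffeomorphisms}
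\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every accessible partially hyperbolic $C^1$ diffeomorphism of a closed manifold is shown to be $C^1$ stably accessible. This was known for center bundles of dimension one and two. Here the center has any dimension, and neither bunching, dynamical coherence nor an invariant volume is assumed.

More generally, each open accessibility class persists under perturbation. We also show that every accessibility class is a rational homology manifold, whose dimension is a lower semicontinuous function of the point and the diffeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

The problem of deciding which points can be joined by paths tangent to prescribed directions goes back to Carath\'eodory's work on thermodynamics. For smooth vector fields it is well understood. The points that can be reached from a given one form an immersed manifold \cite{Su1}, and if this manifold is the whole of a compact phase space, it remains so after a small perturbation \cite{Su2}. Both facts are proved by differentiating the endpoint of a path with respect to the lengths of its legs.

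Brin and Pesin \cite{BP} brought this notion into dynamics. A partially hyperbolic diffeomorphism is \emph{accessible} if any two points can be joined by a path made of finitely many arcs of stable and unstable leaves. It is \emph{stably accessible} if all $C^1$ nearby diffeomorphisms are accessible. Since the work of Grayson, Pugh and Shub \cite{GPS}, \cite{PS}, stable accessibility has been the main route to stable ergodicity. However, the invariant foliations are in general not transversely differentiable, so the classical argument does not apply. A priori, the endpoints of a family of paths could fill the manifold in the manner of a Peano curve, and stop doing so after an arbitrarily small perturbation. It has been conjectured that this never happens (see \cite[\S1.3.4]{Ul} for a recent statement):

\begin{conj}\label{c.open}
Accessibility implies stable accessibility.
\end{conj}

This holds when the stable and unstable bundles are $C^1$ \cite{GPS}, \cite{PS}. Didier \cite{Di} proved it for one-dimensional center, and Avila and Viana \cite{AV} for two-dimensional center. In any dimension, Dolgopyat and Wilkinson \cite{DW} showed that stable accessibility is $C^1$ dense, which leaves undecided whether a given accessible system is stably so. We prove the conjecture in full. Let $\PH(M)$ be the space of partially hyperbolic $C^1$ diffeomorphisms of a closed connected manifold $M$, with the $C^1$ topology.

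\begin{main}
The accessible diffeomorphisms form an open subset of $\PH(M)$.
\end{main}

Burns and Wilkinson \cite[Theorem 0.1]{BW} proved that a $C^2$ volume preserving partially hyperbolic diffeomorphism which is center bunched and accessible is ergodic, and even Kolmogorov. Center bunching is a $C^1$ open condition, so we obtain:

\begin{cor}
Let $f$ be $C^2$, volume preserving, partially hyperbolic, center bunched and accessible. Then $f$ is stably ergodic: every $C^2$ volume preserving diffeomorphism $C^1$ close to $f$ is Kolmogorov.
\end{cor}

Individual accessibility classes were studied by F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and Ures \cite[\S3.1]{HHU} for one-dimensional center. They project a connected piece of a class to a center curve, where it must be either a point or an interval. In the first case short paths cannot leave a plaque. In the second the class gains a dimension, and holonomy shows that it is open. A similar alternative between staying in a plaque and gaining a dimension appears here for arbitrary center, with cohomology in the place of connectedness. We prove the following statement, which contains the Main Theorem as the case $K=M$.

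\begin{teo}\label{t.A}
Let $f\in\PH(M)$, and suppose that the accessibility class of $x$ has non-empty interior. Let $K$ be a compact subset of this class. Then there is $n$ such that, for every $g$ sufficiently $C^1$ close to $f$, each point of $K$ is joined to $x$ by an $su$-path of $g$ with at most $n$ legs, each of length at most one.
\end{teo}

For the classes that are not open, the same authors proposed the following picture \cite{HHU2} (see also \cite[\S1.3.4]{Ul}).

\begin{conj}\label{c.man}
Accessibility classes are topological manifolds, and they and their dimensions vary semicontinuously.
\end{conj}

The classes are known to be manifolds when the center has dimension one \cite{HHU}. For two-dimensional center, see F.~Rodriguez Hertz \cite{RH} and J.~Rodriguez Hertz and V\'asquez \cite{RV}. We do not settle Conjecture \ref{c.man}, but we prove a homological version of it with no restriction on $f$. Below, $\dim_\Q$ is the rational cohomological dimension, and the class $AC_f(x)$ carries its intrinsic topology, defined in \S\ref{s.prelim}.

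\begin{teo}\label{t.B}
For all $f\in\PH(M)$ and $x\in M$, the class $AC_f(x)$ is locally compact, locally path connected, and a homology manifold over $\Q$. The function $(f,x)\mapsto\dim_\Q AC_f(x)$ is lower semicontinuous on $\PH(M)\times M$.
\end{teo}

Several other ideas used here have earlier sources. Deducing stability from a family of paths of non-zero degree is the method of \cite{GPS}, \cite{PS} and \cite{DW}; our task is to show that such a family always exists. Finite-dimensional families of $su$-paths depending continuously on the diffeomorphism are used in \cite{AV}. Minimal carriers of top-dimensional classes are a classical tool for homogeneous spaces, as in Bing and Borsuk \cite{BB}. Proposition \ref{p.lc} is a version for coset spaces of a theorem of Gleason and Palais \cite{GP} on groups. The passage from locally constant homology sheaves to homology manifolds follows Bredon \cite[Chapter V]{Br} and Bryant \cite{Bry}.

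\section{Preliminaries, notation and outline of the proofs}\label{s.prelim}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$. A $C^1$ diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-zero, and a metric for which
\[
\|Tf\,v^s\|<\|Tf\,v^c\|<\|Tf\,v^u\|,\qquad \|Tf\,v^s\|<1<\|Tf\,v^u\|
\]
whenever $v^\sigma\in E^\sigma$ are unit vectors at the same point. The bundles $E^s$ and $E^u$ are tangent to foliations $\W^s_f$ and $\W^u_f$ with $C^1$ leaves. Their local leaves depend continuously on the point and on $f$ \cite{HPS}. This is all the dynamics we shall need.

An \emph{$su$-path} is a concatenation of finitely many $C^1$ arcs, its \emph{legs}, each lying in a leaf of one of these foliations. Let $AC^n_f(x)$ be the set of endpoints of $su$-paths from $x$ with at most $n$ legs, each of length at most one. The \emph{accessibility class} of $x$ is $AC_f(x)=\bigcup_nAC_f^n(x)$. In its \emph{intrinsic topology}, a set is closed when it meets each $AC_f^n(x)$ in a relatively closed set.

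We write $H_*$ for integral singular homology, $|c|$ for the support of a singular chain, and $\dim$ for covering dimension. We write $\Hc^*$ for \v Cech cohomology of compact pairs, with rational coefficients. The standard facts (T1)--(T4) quoted below are stated in Appendix~2.

Paths will be indexed by a group that does not change when $f$ is perturbed. Given $k\geq1$, let $G$ be the free product of $k$ copies $\{\theta^i_t:t\in\R\}$, $1\le i\le k$, of the group $\R$. We call its elements \emph{words}. Define
\[
\omega_n:[-1,1]^{kn}\to G,\qquad
\omega_n(t)=\theta^1_{t_1}\cdots\theta^k_{t_k}\,\theta^1_{t_{k+1}}\cdots\theta^k_{t_{kn}},
\]
and let $G_n$ be the image of $\omega_n$. The sets $G_n$ increase to $G$, and $G_nG_{n'}=G_{n+n'}$. Give $G$ the finest topology making all the $\omega_n$ continuous. The next lemma is checked in Appendix~2.

\begin{lema}\label{l.G}
$G$ is a locally path connected Hausdorff topological group. Each $G_n$ is compact, metrizable and finite-dimensional. Every compact subset of $G$ lies in some $G_n$.
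\end{lema}

By a \emph{coset space} we mean $X=G/L$, where $L$ is a closed subgroup. We denote by $\Phi:G\to X$ the projection, which is open, and put $o=\Phi(1)$ and $X_n=\Phi(G_n)$. The space $X$ is Hausdorff and locally path connected, $G$ acts continuously on it, and each $X_n$ is compact and metrizable. We say that $X$ has \emph{bounded dimension} if $\sup_n\dim X_n<\infty$. The identity component of $L$ is denoted by $L^\circ$.

If $L_0$ is an open subgroup of $L$, then $L_0$ is closed and contains $L^\circ$. Moreover $G/L_0\to G/L$ is a local homeomorphism. Indeed, it is continuous and open, and it is injective on the image of $wV$ whenever $w\in G$ and $V^{-1}V\cap L\subset L_0$.

\subsection{Proof of Theorem \ref{t.A}}

We first realize the accessibility classes as orbits of $G$. This is done in Appendix~1.

\begin{propa}\label{p.model}
Given $f\in\PH(M)$, there are integers $k,\ell$, a neighborhood $\U$ of $f$, and for each $g\in\U$ an action $(w,y)\mapsto w_g(y)$ of $G$ on $M$, such that for every $n$:
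\begin{enumerate}
\item $(g,w,y)\mapsto w_g(y)$ is continuous on $\U\times G_n\times M$;
\item $(G_n)_g(y)\subset AC_g^{\ell n}(y)$ and $AC^n_g(y)\subset (G_{\ell n})_g(y)$ for all $g\in\U$ and $y\in M$.
\end{enumerate}
\end{propa}

Let $L=\{w:w_f(x)=x\}$ and $X=G/L$. The map $wL\mapsto w_f(x)$ is a continuous injection of $X$ into $M$, with image $AC_f(x)$. It embeds each $X_n$, so $X$ has bounded dimension. A subset of $X$ is closed if and only if it meets each $X_n$ in a closed set. Hence, by (2), $X$ is the class $AC_f(x)$ with its intrinsic topology.

The next statement is analogous to the alternative of \cite{HHU}.

\begin{propa}\label{p.lc}
If a coset space $X$ has bounded dimension, then each of its points has a compact neighborhood contained in some $X_n$.
\end{propa}

For an open class this says nothing new. The point is to apply it to $G/L^\circ$, where it gives information about the closed $su$-paths.

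\begin{propa}\label{p.loops}
If $X=G/L$ has bounded dimension, then $L$ has an open subgroup $L_0$ such that $L_0/L^\circ$ is profinite. If $X$ is a topological manifold, then $L^\circ$ is open in $L$.
\end{propa}

When $L^\circ$ is open, local homology classes can be transported unambiguously over a neighborhood of fixed size. From this we shall get a family of paths of degree one.

\begin{propa}\label{p.degree}
If $X=G/L$ is a topological $d$-manifold, then
\[
\Phi_*:H_d(G,G\setminus L)\to H_d(X,X\setminus\{o\})\cong\Z
\]
is onto.
\end{propa}

These three propositions are proved in \S\ref{s.open}. Let us deduce the theorem from them.

Suppose that $AC_f(x)$ has non-empty interior. Being an orbit of a group of homeomorphisms, it is open. By Baire's theorem, the image of some $X_n$ contains a non-empty open subset of $M$. The inverse of the bijection $X\to AC_f(x)\subset M$ is continuous on that open set, and therefore everywhere, by equivariance. So $X$ is identified with an open subset of $M$.

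Write $\Phi_g(w)=w_g(x)$. By Proposition \ref{p.degree}, there is a singular $d$-chain $c$ in $G$ such that $x\notin\Phi_f(|\partial c|)$ and $\Phi_f c$ generates $H_d(M,M\setminus\{x\})$. Choose $n_0$ with $|c|\subset G_{n_0}$, and a small closed ball $B$ centered at $x$ and disjoint from $\Phi_f(|\partial c|)$. For all $y\in B$, the map
\[
H_d(M,M\setminus B)\to H_d(M,M\setminus\{y\})
\]
is an isomorphism. In particular $\Phi_fc$ generates $H_d(M,M\setminus B)$.

If $g$ is close to $f$, then $\Phi_g$ is uniformly close to $\Phi_f$ on $G_{n_0}$, and the homotopy between them along short geodesics keeps the image of $|\partial c|$ outside $B$. Thus $\Phi_gc$ is non-zero in $H_d(M,M\setminus\{y\})$ for every $y\in B$. It follows that
\begin{equation}\label{e.ball}
B\subset (G_{n_0})_g(x).
\end{equation}

Finally, write $K$ as a finite union of compact sets $K_j$, for each of which there is a word $w^j$ with $w^j_f(K_j)\subset\inte B$. These inclusions persist for $g$ close to $f$. If $G_{n_1}$ contains the inverses of all the $w^j$, then \eqref{e.ball} gives
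\[
K\subset (G_{n_1+n_0})_g(x)\subset AC_g^{\ell(n_1+n_0)}(x).
\]
This proves Theorem \ref{t.A} and the Main Theorem. \qed

\begin{obs}
The same argument applies to any $k$ continuous flows on $M$, since they define an action of $G$. If the group they generate acts transitively, then so does the group generated by any $k$ continuous flows that are uniformly close enough to them on $[-1,1]\times M$.
\end{obs}

\subsection{Proof of Theorem \ref{t.B}}

For a locally compact Hausdorff space $X$, the number $\dim_\Q X$ is the supremum of the $m$ such that $\Hc^m(K,A)\neq0$ for some compact pair in $X$. It is a local invariant, and it is at most the supremum of the covering dimensions of the compact subsets \cite[II.16]{Br}. By Proposition \ref{p.lc}, it is finite for coset spaces of bounded dimension.

Let $\cH_q$ be the sheaf on $X$ generated by $U\mapsto H^q_c(U;\Q)^*$, the dual of sheaf cohomology with compact supports. This is the local Borel--Moore homology sheaf. One calls $X$ a \emph{homology $m$-manifold over $\Q$} if $\dim_\Q X<\infty$, $\cH_q=0$ for $q\ne m$, and $\cH_m$ is locally constant with stalk $\Q$ \cite[V.9]{Br}.

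In the next two statements, proved in \S\ref{s.man}, $X=G/L$ has bounded dimension, $L/L^\circ$ is profinite, and $m=\dim_\Q X$.

\begin{propb}\label{p.hm}
$X$ is a homology $m$-manifold over $\Q$.
\end{propb}

\begin{propb}\label{p.ess}
There is a point of $X$ each of whose neighborhoods contains a compact pair $(Y,A)$ with the following property: for some compact pair $(Z,C)$ in $G$, the map $\Phi$ sends $(Z,C)$ into $(Y,A)$, and $\Phi^*:\Hc^m(Y,A)\to\Hc^m(Z,C)$ is not zero.
\end{propb}

Write $AC_f(x)=G/L$ as before. It is locally path connected, and it is locally compact by Proposition \ref{p.lc}. Take $L_0$ from Proposition \ref{p.loops}; its identity component is $L^\circ$. The map $G/L_0\to G/L$ is a surjective local homeomorphism, so $G/L_0$ has bounded dimension by (T2), and both propositions apply to it. Being a homology manifold is a local property. Hence $AC_f(x)$ is a homology manifold of dimension $m=\dim_\Q AC_f(x)$.

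For the semicontinuity, take $(Y,A)$ in $G/L_0$ as in Proposition \ref{p.ess}, so small that it embeds in $M$. Regard it as a pair in $M$. Then the map $(Z,C)\to(Y,A)$ is $w\mapsto w_f(x)$. Choose a class in $\Hc^m(Y,A)$ whose pull-back is not zero. By (T1), it extends to a class $\alpha\in\Hc^m(Y_\eps,A_\eps)$ for some $\eps>0$, where the subscript denotes the closed $\eps$-neighborhood in $M$.

For $(g,y)$ close to $(f,x)$, the map $\Psi(w)=w_g(y)$ is homotopic to $w\mapsto w_f(x)$ as a map $(Z,C)\to(Y_\eps,A_\eps)$. So $\Psi^*\alpha\neq0$, and therefore $\Hc^m(\Psi(Z),\Psi(C))\ne0$. The set $\Psi(Z)$ lies in some $(G_n)_g(y)$, on which the intrinsic topology of $AC_g(y)$ agrees with that of $M$. We conclude that $\dim_\Q AC_g(y)\geq m$. \qed

\begin{ques}
Is $L^\circ$ open in $L$ for every accessibility class? By Proposition \ref{p.loops}, this is necessary for Conjecture \ref{c.man}.
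\end{ques}

\section{Open classes are covered with degree one}\label{s.open}

\subsection{Plaque Lemma}

Let $X$ be a coset space of bounded dimension. By (T2), there is a largest $m\ge0$ such that $\Hc^m(K,A)\neq0$ for some compact pair contained in some $X_n$. Fix such a pair and a non-zero class $\alpha\in\Hc^m(K,A)$.

Consider the compact sets $K'$, with $A\subset K'\subset K$, for which the restriction of $\alpha$ to $(K',A)$ is not zero. By (T1), this family contains the intersection of each of its chains. By Zorn's lemma it has a minimal element, and we replace $K$ by it. Note that $K\neq A$.

One should think of $K$ as a plaque with boundary $A$. The lemma says that a point of the plaque can only be moved out of it through the boundary.

\begin{lema}[Plaque Lemma]\label{l.plaque}
Let $z\in K\setminus A$, and let $(w_t)_{0\le t\le1}$ be a path in $G$ with $w_0=1$. If $w_t^{-1}z\notin A$ for all $t$, then $w_1^{-1}z\in K$.
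\end{lema}

\begin{proof}
Suppose that $z\notin w_1K$, and put
\[
Y=\bigcup_t w_tK,\qquad C=w_1K\cup\bigcup_tw_tA .
\]
By Lemma \ref{l.G}, these are compact subsets of some $X_{n'}$. We have $A\subset C$ and $z\notin C$. By minimality of $K$, the class $\alpha$ vanishes on $(K\cap C,A)$. The exact sequence of the triple $(K,K\cap C,A)$ shows that $\alpha$ comes from
\[
\Hc^m(K,K\cap C)\cong\Hc^m(K\cup C,C).
\]
In the exact sequence
\[
\Hc^m(Y,C)\to\Hc^m(K\cup C,C)\to\Hc^{m+1}(Y,K\cup C)
\]
the last group is zero, by maximality of $m$. Hence $\alpha$ is in the image of $i^*$, where $i:(K,A)\to(Y,C)$ is the inclusion.

On the other hand, the maps $w_t:(K,A)\to(Y,C)$ form a homotopy from $i$ to a map with image in $C$. So $i^*=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.lc}]
Fix $z\in K\setminus A$. The open set $\{w:w^{-1}z\notin A\}$ contains a path connected open neighborhood $P$ of $1$. By the Plaque Lemma, the open set $P^{-1}z$ is contained in $K$. So $K$ is a compact neighborhood of $z$. Its translates give the required neighborhoods of the other points.
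\end{proof}

\subsection{The group of closed paths}

\begin{proof}[Proof of Proposition \ref{p.loops}]
Let $T=G/L^\circ$. The fibers of the projection $T\to X$ are closed and homeomorphic to the group $L/L^\circ$, which is totally disconnected by (T3). So $T_n\to X_n$ is a map of compact metrizable spaces with totally disconnected fibers, and $\dim T_n\le\dim X_n$ by (T2). By Proposition \ref{p.lc}, $T$ is locally compact. Its closed subset $L/L^\circ$ is then a locally compact totally disconnected group. By (T3), it has a profinite open subgroup $L_0/L^\circ$. This is the first claim.

Assume now that $X$ is a manifold. Then $G/L_0$ is locally Euclidean. Fix a neighborhood $B$ of its base point homeomorphic to an open ball, and a connected open neighborhood $P$ of $1$ in $G$ that projects into $B$.

Let $L_1$ be any open normal subgroup of $L_0$. The finite group $L_0/L_1$ acts freely on the right on the Hausdorff space $G/L_1$, with quotient $G/L_0$. So $G/L_1\to G/L_0$ is a covering, and it is trivial over $B$. The image of $P$ in $G/L_1$ is connected, hence it lies in one sheet. If $w\in P\cap L_0$, then $wL_1$ and $L_1$ lie in this sheet and in the same fiber, so $w\in L_1$.

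The set $P$ does not depend on $L_1$, and the intersection of all the $L_1$ is $L^\circ$. Thus $P\cap L_0\subset L^\circ$, and $L^\circ$ is open in $L$.
\end{proof}

\subsection{Transport of germs}

We regard a sheaf $\cS$ of abelian groups on $X=G/L$ as its space of germs. Call it a \emph{$G$-sheaf} if $G$ acts on $\cS$, each $w$ maps the stalk $\cS_y$ isomorphically onto $\cS_{wy}$, and $w\mapsto wa$ is continuous for each germ $a$. It is enough to check this continuity at $w=1$, for all $a$.

\begin{lema}\label{l.sheaf}
Let $\cS$ be a $G$-sheaf.
\begin{enumerate}
\item The stabilizer of each $a\in\cS_o$ is an open subgroup of $L$. In particular, $L^\circ$ acts trivially on $\cS_o$.
\item Let $F\subset\cS_o$ be an $L$-invariant subgroup on which some open subgroup $L'$ of $L$ acts trivially. Then $GF$ is a locally constant subsheaf of $\cS$, with stalk $F$ at $o$.
\end{enumerate}
Consequently, if $X$ is a manifold, every $G$-sheaf on $X$ is locally constant.
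\end{lema}

\begin{proof}
The first claim holds because stalks are discrete.

For the second, take an open neighborhood $V$ of $1$ with $V^{-1}V\cap L\subset L'$, and any $w_0\in G$. For $a\in F$, the formula
\[
s_a(wo)=wa,\qquad w\in w_0V,
\]
gives a well defined section over the open set $w_0Vo$. It is continuous because $\Phi$ is open. At each point $wo$ of this set, $a\mapsto s_a(wo)$ is an isomorphism from $F$ onto $wF=GF\cap\cS_{wo}$. Continuous sections over open sets have open images, so the $s_a$ trivialize $GF$ over $w_0Vo$.

If $X$ is a manifold, Proposition \ref{p.loops} allows us to take $L'=L^\circ$ and $F=\cS_o$.
\end{proof}

\subsection{Proposition \ref{p.degree}}

Let $X=G/L$ be a $d$-manifold. We treat two cases at once: $\pi:Z\to X$ is either $\Phi:G\to X$ or the identity of $X$. In both, $G$ acts continuously on $Z$ on the left and $\pi$ is equivariant. For compact sets $K'\subset K$ in $X$, put
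\[
h_q(K,K')=H_q(Z\setminus\pi^{-1}K',\,Z\setminus\pi^{-1}K),\qquad h_q(K)=h_q(K,\emptyset).
\]
Inclusions induce restriction maps $h_q(K)\to h_q(K')$. All the subsets of $Z$ involved are open. So singular homology provides excision isomorphisms
\[
h_q(K_1\cup K_2,K_2)\cong h_q(K_1,K_1\cap K_2),
\]
Mayer--Vietoris sequences
\[
\cdots\to h_{q+1}(K_1\cap K_2)\to h_q(K_1\cup K_2)\to h_q(K_1)\oplus h_q(K_2)\to\cdots
\]
and, for $K''\subset K'\subset K$, exact sequences
\begin{equation}\label{e.triple}
\cdots\to h_{q+1}(K',K'')\to h_q(K,K')\to h_q(K,K'')\to h_q(K',K'')\to\cdots
\end{equation}
Since chains have compact support, we also have:
\begin{itemize}
\item[(C)] Each class in $h_q(K')$ extends to a compact neighborhood of $K'$. If a class in $h_q(K)$ vanishes on $K'\subset K$, then it vanishes on a compact neighborhood of $K'$ in $K$.
\end{itemize}

Let $\cS_q$ be the sheaf generated by $U\mapsto H_q(Z,Z\setminus\pi^{-1}U)$. Its stalk at $y$ is $h_q(\{y\})$. A $q$-chain $c$ in $Z$ defines a continuous section $y\mapsto[c]_y$ over the open set $O_c=X\setminus\pi(|\partial c|)$, and every germ is of this form.

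\begin{lema}\label{l.const}
The sheaves $\cS_q$ are locally constant.
\end{lema}

\begin{proof}
The group acts by $w[c]_y=[wc]_{wy}$. Given $c$ and $y\in O_c$, take a path connected neighborhood $P$ of $1$ with $P^{-1}Py\subset O_c$. Join $1$ to $w\in P$ by a path $w_t$ in $P$. Then $wy\notin\pi(w_t|\partial c|)$ for all $t$. So $c$ and $wc$ are homologous relative to $Z\setminus\pi^{-1}(wy)$, that is,
\[
w[c]_y=[c]_{wy}\qquad\text{for all }w\in P.
\]
The right hand side is continuous in $w$. Hence $\cS_q$ is a $G$-sheaf, and Lemma \ref{l.sheaf} applies.
\end{proof}

Identify a neighborhood of $o$ with $\R^d$, so that $o=0$. A \emph{box} is a product of non-empty compact intervals, some of which may be points.

\begin{lema}\label{l.box}
For every box $Q$, every $y\in Q$ and every $q$, the restriction $h_q(Q)\to h_q(\{y\})$ is an isomorphism.
\end{lema}

\begin{proof}
By Lemma \ref{l.const}, $\cS_q$ is constant on $\R^d$. So each germ at a point of $Q$ extends to exactly one continuous section over $Q$. We must show that the natural map $\rho$ from $h_q(Q)$ to the group of these sections is bijective.

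We use induction on the dimension of $Q$, for all $q$ simultaneously. The case of a point is trivial. Otherwise, reorder the coordinates and write $Q=Q'\times I$, with $I$ non-degenerate. For a compact interval $J\subset I$, put $Q_J=Q'\times J$. By induction, $\rho$ is bijective for every slice $Q_{\{t\}}$.

Let $s$ be a section over $Q$. For each $t\in I$, its restriction to $Q_{\{t\}}$ comes from a class. By (C), this class extends to $Q_J$ for some interval $J$ that is a neighborhood of $t$ in $I$. The section defined by the extension agrees with $s$ on the slice, and hence on $Q_J$. We can therefore cut $I$ into finitely many consecutive intervals over each of which $s$ comes from a class. Adjacent classes agree on their common slice, because $\rho$ is injective there. By Mayer--Vietoris they can be glued one after the other. So $\rho$ is onto, and the same argument applies to every $Q_J$ and every degree.

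In particular, $h_{q+1}(Q_J)\to h_{q+1}(Q_{\{t\}})$ is onto whenever $t\in J$. If $J$ and $J'$ meet exactly at a common endpoint, the Mayer--Vietoris sequence then shows that
\begin{equation}\label{e.inj}
h_q(Q_{J\cup J'})\to h_q(Q_J)\oplus h_q(Q_{J'})\quad\text{is injective.}
\end{equation}
Suppose now that $a\in h_q(Q)$ and $\rho(a)=0$. Then $a$ vanishes on every slice. By (C), it vanishes on $Q_J$ for each interval $J$ of a fine enough subdivision of $I$. Repeated use of \eqref{e.inj} gives $a=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.degree}]
Regard $\R^j$ as $\R^j\times\{0\}\subset\R^d$. Let $1\le j\le d$, and let $D\subset\R^{j-1}$ be a finite union of boxes. Then
\begin{equation}\label{e.cyl}
h_*(D\times[0,1],\,D\times\{1\})=0 .
\end{equation}
Indeed, this says that $h_*(D\times[0,1])\to h_*(D\times\{1\})$ is an isomorphism. For one box it follows from Lemma \ref{l.box}. The general case follows by induction on the number of boxes, using Mayer--Vietoris and the five lemma.

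Let $I^j=[0,1]^j$, and let $\partial I^j$ be its boundary in $\R^j$. Thus $I^0=\{o\}$ and $\partial I^0=\emptyset$. Consider the top face of $I^j$, and the union of all its faces except the bottom one:
\[
F_j=I^{j-1}\times\{1\},\qquad E_j=F_j\cup(\partial I^{j-1}\times[0,1]).
\]
By \eqref{e.cyl} with $D=I^{j-1}$, we have $h_*(I^j,F_j)=0$. By \eqref{e.cyl} with $D=\partial I^{j-1}$ and excision, $h_*(E_j,F_j)=0$. So $h_*(I^j,E_j)=0$, by \eqref{e.triple}.

Now $\partial I^j=I^{j-1}\cup E_j$ and $I^{j-1}\cap E_j=\partial I^{j-1}$. Excision and the sequence \eqref{e.triple} for $E_j\subset\partial I^j\subset I^j$ give
\[
h_{q+1}(I^{j-1},\partial I^{j-1})\cong h_{q+1}(\partial I^j,E_j)\cong h_q(I^j,\partial I^j).
\]
Composing these isomorphisms for $j=1,\dots,d$, we obtain
\[
h_d(\{o\})\cong h_0(I^d,\partial I^d)\cong H_0(\pi^{-1}(\inte I^d)).
\]
The last step holds because $Z\setminus\pi^{-1}(\partial I^d)$ is the disjoint union of the open sets $\pi^{-1}(\inte I^d)$ and $Z\setminus\pi^{-1}(I^d)$.

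All these isomorphisms are induced by inclusions or are connecting homomorphisms. So they commute with the map $\Phi_*$ from the case $Z=G$ to the case $Z=X$. This identifies the homomorphism in the statement with
\[
\Phi_*:H_0(\Phi^{-1}(\inte I^d))\to H_0(\inte I^d)=\Z ,
\]
which is onto because $\Phi^{-1}(\inte I^d)$ is not empty.
\end{proof}

\section{Accessibility classes are homology manifolds}\label{s.man}

This section is not used in the proof of Theorem \ref{t.A}. In it, $X=G/L$ has bounded dimension, $L/L^\circ$ is profinite, and $m=\dim_\Q X$. All sheaves are sheaves of $\Q$-vector spaces.

\subsection{Definitions}

We need two facts from sheaf theory. The first concerns dimension \cite[II.16]{Br}.

\begin{itemize}
\item[(S1)] On a locally compact Hausdorff space with $\dim_\Q=m<\infty$, one has $H^p_c(U;\cS)=0$ for all $p>m$, all open sets $U$ and all sheaves $\cS$. Moreover, $H^m_c(U;\Q)\ne0$ for some open set $U$.
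\end{itemize}

Since $X$ is homogeneous and $\dim_\Q$ is local, all non-empty open subsets of $X$ have dimension $m$. Passing to a component, we see that \emph{each of them contains a connected open set $U$ with $H^m_c(U;\Q)\neq0$}.

For a Hausdorff space $W$, put $H^c_j(W)=\varinjlim_K\Hc^j(K)^*$, where $K$ runs over the compact subsets of $W$. This is zero for $j<0$. If $U\subset X$ is open, connected and non-empty, then $H^c_0(U)=\Q$, generated by the class of any point. Indeed, $U$ is locally compact and locally connected, so each of its compact subsets lies in a connected one.

\begin{itemize}
\item[(S2)] Let $\pi:Z\to X$ be a proper map, where $Z$ is locally compact Hausdorff and $\dim_\Q Z<\infty$. Let $\cH_q(\pi)$ be the sheaf generated by $U\mapsto H^q_c(\pi^{-1}U;\Q)^*$. For each open $U\subset X$ there is a spectral sequence
\[
E_2^{p,-q}=H^p_c(U;\cH_q(\pi))\ \Longrightarrow\ H^c_{q-p}(\pi^{-1}U),
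\]
natural with respect to maps of such spaces over $X$.
\end{itemize}

This is the compactly supported hypercohomology spectral sequence of the direct image of the dualizing complex of $Z$. See \cite[Chapter V]{Br} or \cite[Chapters VI and IX]{Iv}.

For the identity of $X$, these sheaves are the $\cH_q$ of \S\ref{s.prelim}. We also put
\[
\cG_q=\varinjlim_n\cH_q(\Phi|_{G_n}).
\]
Direct limits are exact and commute with $H^p_c$, and all the spectral sequences lie in the strip $0\le p\le m$. So (S2) gives in the limit
\[
E_2^{p,-q}=H^p_c(U;\cG_q)\ \Longrightarrow\ H^c_{q-p}(\Phi^{-1}U).
\]
The map $\Phi$ induces homomorphisms $\cG_q\to\cH_q$, and a morphism from this spectral sequence to that of the identity.

\subsection{Vanishing below the dimension}

\begin{lema}\label{l.sum}
Each of the sheaves $\cG_q$ and $\cH_q$ is a direct sum of locally constant sheaves of finite rank.
\end{lema}

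\begin{proof}
Left translations define linear actions of $G$ on these sheaves. We check that they are $G$-sheaves. Let $a\in\cG_q$ be the germ at $y$ of a functional $\lambda$ on
\[
H^q_c(G_n\cap\Phi^{-1}U;\Q)=\Hc^q(G_n,G_n\setminus\Phi^{-1}U).
\]
Take an open set $V\ni y$ and a path connected neighborhood $P$ of $1$ with $P^{-1}V\subset U$. A path in $P$ from $1$ to $w$ gives, for large $n'$, a homotopy of maps of compact pairs
\[
(G_n,G_n\setminus\Phi^{-1}U)\to(G_{n'},G_{n'}\setminus\Phi^{-1}V)
\]
between the inclusion and translation by $w$. So $\lambda$ and its translate by $w$ define the same section over $V$. For $w$ near $1$, it follows that $wa$ is the germ of $\lambda$ at $wy$, which is continuous in $w$. For $\cH_q$ the argument is the same, with the maps $(X^+,X^+\setminus U)\to(X^+,X^+\setminus V)$, where $X^+$ is the one-point compactification.

By Lemma \ref{l.sheaf}(1), the stalk at $o$ is a representation of the profinite group $L/L^\circ$ with open stabilizers. Each vector therefore lies in a finite-dimensional invariant subspace on which the action factors through a finite discrete quotient. By Maschke's theorem, the stalk is a sum, and hence a direct sum, of irreducible subspaces $F_i$ of this kind. By Lemma \ref{l.sheaf}(2), each $GF_i$ is a locally constant subsheaf. The map from $\bigoplus_i GF_i$ to the given sheaf is an isomorphism on every stalk.
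\end{proof}

\begin{lema}\label{l.corner}
For $q<m$ we have $\cG_q=\cH_q=0$. For every open $U\subset X$ there are isomorphisms, compatible with the maps induced by $\Phi$,
\[
H^m_c(U;\cG_m)\cong H^c_0(\Phi^{-1}U),\qquad H^m_c(U;\cH_m)\cong H^c_0(U).
\]
\end{lema}

\begin{proof}
We argue with $\cG$; the other case is identical. Suppose that $\cG_{q'}=0$ for all $q'<q$, as is the case for $q=0$. The differentials leaving the position $(m,-q)$ vanish by (S1). Those arriving at it come from the positions $(m-r,-(q-r+1))$, $r\geq2$, where the terms are zero. For the same two reasons, all other terms of total degree $m-q$ are zero. Hence there is a natural isomorphism
\begin{equation}\label{e.corner}
H^m_c(U;\cG_q)\cong H^c_{q-m}(\Phi^{-1}U).
\end{equation}

If $\cG_q\neq0$, then by Lemma \ref{l.sum} it has a non-zero locally constant direct summand. Choose $U$ on which this summand is constant, and with $H^m_c(U;\Q)\neq0$. The left side of \eqref{e.corner} is then non-zero, which forces $q\ge m$. By induction, $\cG_q=0$ for all $q<m$, and \eqref{e.corner} holds for $q=m$.
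\end{proof}

\subsection{Propositions \ref{p.hm} and \ref{p.ess}}

\begin{proof}[Proof of Proposition \ref{p.hm}]
The sheaf $\cH_q$ vanishes for $q>m$ by (S1), and for $q<m$ by Lemma \ref{l.corner}. That lemma also gives $H^m_c(U;\cH_m)\cong\Q$ for every non-empty connected open set $U$. In particular $\cH_m\neq0$.

Suppose that its stalks have dimension greater than one. By Lemma \ref{l.sum}, it has a locally constant direct summand of finite rank $r\geq2$. Choose a connected open set $U$ on which this summand is constant, and with $H^m_c(U;\Q)\neq0$. Then $H^m_c(U;\Q)^r$ embeds in $\Q$, which is impossible. So $\cH_m$ has rank one, and it is locally constant by Lemma \ref{l.sum}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.ess}]
For a non-empty connected open set $U$, the map $H^c_0(\Phi^{-1}U)\to H_0^c(U)$ sends the class of a point to a generator. By Lemma \ref{l.corner}, the homomorphism $\cG_m\to\cH_m$ is therefore non-zero on the stalk at some point $y$. So there is $n$ such that
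\[
\Phi^*:H^m_c(U;\Q)\to H^m_c(G_n\cap\Phi^{-1}U;\Q)
\]
is non-zero for all sufficiently small open neighborhoods $U$ of $y$. Take such a $U$ with compact closure $Y$ inside the given neighborhood of $y$, and put
\[
A=Y\setminus U,\qquad Z=G_n\cap\Phi^{-1}Y,\qquad C=G_n\cap\Phi^{-1}A.
\]
The map above is then $\Phi^*:\Hc^m(Y,A)\to\Hc^m(Z,C)$.
\end{proof}

\section*{Appendix 1}
\subsection*{Flows along the invariant foliations}

We prove Proposition \ref{p.model}. Fix $\sigma\in\{s,u\}$ and $z\in M$, and let $\nu=\dim E^\sigma$. Take smooth coordinates $(a,b)\in\R^\nu\times\R^{d-\nu}$ centered at $z$, in which $E^\sigma_f(z)$ is horizontal. After rescaling, $E^\sigma_g$ has slope as small as we wish on $[-4,4]^d$, for all $g$ in a neighborhood $\U$ of $f$.

For $b\in[-2,2]^{d-\nu}$, the leaf of $\W^\sigma_g$ through $(0,b)$ then contains the graph of a $C^1$ map $\gamma_{g,b}$ on $[-2,2]^\nu$, with small derivative and $\gamma_{g,b}(0)=b$. Graphs with different $b$ are disjoint, so
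\[
\psi_g:[-2,2]^d\to M,\qquad\psi_g(a,b)=(a,\gamma_{g,b}(a)),
\]
is an embedding. By the continuous dependence of local leaves, it is jointly continuous in $(g,a,b)$.

If $O\subset(-2,2)^d$ is open, then
\[
\widehat O=\{(g,y)\in\U\times M:y\in\psi_g(O)\}
\]
is open. Indeed, on a small ball in $O$ around $\psi_g^{-1}(y)$, the embedding $\psi_g$ has degree $\pm1$ at $y$, and this persists when $g$ and $y$ are changed slightly.

Choose a smooth function $\beta:\R^d\to[0,1]$, supported in $(-2,2)^d$ and equal to $1$ on $[-1,1]^d$. For $1\le i\le\nu$, let $\xi^i_t$ be the flow of $\beta\,\partial/\partial a_i$. Define a flow $\phi^i_{g,t}$ on $M$ to be $\psi_g\circ\xi^i_t\circ\psi_g^{-1}$ on the image of $\psi_g$, and the identity elsewhere.

The map $(g,t,y)\mapsto\phi^i_{g,t}(y)$ is continuous on the closed set where $y\in\psi_g([-2,2]^d)$, because $\psi_g^{-1}(y)$ is continuous there by compactness of the cube. It equals $y$ on the closed set where $y\notin\psi_g((-2,2)^d)$. So it is continuous everywhere. For $|t|\le1$, it moves each point along an arc of a leaf of $\W_g^\sigma$ of uniformly bounded length.

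For each $\sigma$, choose finitely many such charts $\psi^j$, and compact sets $K_j\subset\psi^j_f((-1,1)^d)$ whose interiors cover $M$. Since the sets $\widehat O$ are open, we can shrink $\U$ so that $K_j\subset\psi^j_g((-1,1)^d)$ for all $g\in\U$. Number the flows of all these charts, for both values of $\sigma$, from $1$ to $k$, and let $\theta^i_t$ act as the $i$th flow at time $t$. This defines the actions of $G$.

The map $(g,t,y)\mapsto\omega_n(t)_g(y)$ is continuous. Since $\mathrm{id}\times\omega_n\times\mathrm{id}$ is a closed surjection onto $\U\times G_n\times M$, property (1) follows. The first inclusion in (2) follows from the bound on the lengths of the arcs.

For the second inclusion, let $\delta$ be a Lebesgue number of the two covers. An arc of a leaf of $\W^\sigma_g$ of length less than $\delta$ lies in one of the corresponding sets $K_j$. By connectedness, it lies in a single plaque $\psi_g^j((-1,1)^\nu\times\{b\})$. There the flows are the coordinate translations, so an element of $G_{2d}$ takes one end of the arc to the other. It remains to cut each leg of length at most one into at most $1+1/\delta$ such arcs. \qed

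\section*{Appendix 2}
\subsection*{Topological facts}

The following classical results were used.

\begin{itemize}
\item[(T1)] On compact Hausdorff pairs, \v Cech cohomology is homotopy invariant, has exact sequences of triples, and satisfies $\Hc^*(K\cup C,C)\cong\Hc^*(K,K\cap C)$. The cohomology of the intersection of a nested family of compact pairs is the direct limit of their cohomologies \cite[Chapters IX and X]{ES}.

\item[(T2)] If $(K,A)$ is a compact metrizable pair, then $\Hc^q(K,A)=0$ for $q>\dim K$. If a continuous map $K\to K'$ of compact metrizable spaces has totally disconnected fibers, then $\dim K\le\dim K'$. A separable metrizable space which is a countable union of closed sets of dimension at most $n$ has dimension at most $n$ \cite[Chapters III, VI and VIII]{HW}.

\item[(T3)] The quotient of a topological group by its identity component is totally disconnected. A locally compact totally disconnected group has a compact open subgroup. Such a subgroup is profinite: its open normal subgroups have finite index and trivial intersection \cite[\S7]{HR}.

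\item[(T4)] Let a Hausdorff space $W$ be the inductive limit of an increasing sequence of compact subsets $W_n$. Then each compact subset of $W$ lies in some $W_n$, and $W\times W$ is the inductive limit of the $W_n\times W_n$ \cite{FT}.
\end{itemize}

\subsection*{The group of words}

Lemma \ref{l.G} belongs to the standard theory of free products of topological groups. Here is a direct proof.

Let $w=\theta^{i_1}_{t_1}\cdots\theta^{i_r}_{t_r}\ne1$ be reduced, so that $t_j\neq0$ and $i_j\neq i_{j+1}$. With $e_{a,b}$ the elementary matrices of size $r+1$, put $N_i=\sum_{j:\,i_j=i}e_{j,j+1}$. Then $N_i^2=0$, so $\theta^i_t\mapsto I+tN_i$ defines a continuous homomorphism $G\to GL(r+1,\R)$. The $(1,r+1)$ entry of the image of $w$ is $t_1\cdots t_r\neq0$. Thus continuous homomorphisms to matrix groups separate points, and $G$ is Hausdorff.

Each $G_n$ is a Hausdorff continuous image of a cube, so it is compact and metrizable, and $\omega_n$ is a closed map. Hence $G$ is the inductive limit of the $G_n$, and (T4) applies. Multiplication on $G_n\times G_n$ and inversion on $G_n$ are induced by continuous maps between cubes. So $G$ is a topological group. It is locally path connected because it is a quotient of a disjoint union of cubes.

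Finally, fix a sequence of indices $i_1,\dots,i_r$ with $i_j\ne i_{j+1}$, and compact intervals not containing $0$ for the $t_j$. The corresponding reduced words form an embedded cube. Countably many such cubes with $r\le kn$ cover $G_n$, so $\dim G_n\le kn$ by (T2). \qed

\begin{thebibliography}{HHU2}

\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Stable accessibility with 2-dimensional center}, Ast\'erisque 416 (2020), 301--320.

\bibitem[BB]{BB} R. H. Bing, K. Borsuk, \emph{Some remarks concerning topologically homogeneous spaces}, Ann. of Math. 81 (1965), 100--111.

\bibitem[Br]{Br} G. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem[BP]{BP} M. Brin, Ya. Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974), 170--212.

\bibitem[Bry]{Bry} J. Bryant, \emph{Homologically arc-homogeneous ENRs}, Geom. Topol. Monogr. 9 (2006), 1--6.

\bibitem[BW]{BW} K. Burns, A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010), 451--489.

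\bibitem[Di]{Di} Ph. Didier, \emph{Stability of accessibility}, Ergodic Theory Dynam. Systems 23 (2003), 1717--1731.

\bibitem[DW]{DW} D. Dolgopyat, A. Wilkinson, \emph{Stable accessibility is $C^1$ dense}, Ast\'erisque 287 (2003), 33--60.

\bibitem[ES]{ES} S. Eilenberg, N. Steenrod, \emph{Foundations of algebraic topology}, Princeton Univ. Press, 1952.

\bibitem[FT]{FT} S. Franklin, B. Smith Thomas, \emph{A survey of $k_\omega$-spaces}, Topology Proc. 2 (1977), 111--124.

\bibitem[GP]{GP} A. Gleason, R. Palais, \emph{On a class of transformation groups}, Amer. J. Math. 79 (1957), 631--648.

\bibitem[GPS]{GPS} M. Grayson, C. Pugh, M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994), 295--329.

\bibitem[HR]{HR} E. Hewitt, K. Ross, \emph{Abstract harmonic analysis I}, Springer, 1963.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

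\bibitem[HW]{HW} W. Hurewicz, H. Wallman, \emph{Dimension theory}, Princeton Univ. Press, 1941.

\bibitem[Iv]{Iv} B. Iversen, \emph{Cohomology of sheaves}, Springer, 1986.

\bibitem[PS]{PS} C. Pugh, M. Shub, \emph{Stably ergodic dynamical systems and partial hyperbolicity}, J. Complexity 13 (1997), 125--179.

\bibitem[RH]{RH} F. Rodriguez Hertz, \emph{Stable ergodicity of certain linear automorphisms of the torus}, Ann. of Math. 162 (2005), 65--107.

\bibitem[HHU]{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008), 353--381. Section numbers refer to arXiv:math/0610864.

\bibitem[HHU2]{HHU2} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, \emph{A survey of partially hyperbolic dynamics}, Fields Inst. Commun. 51 (2007), 35--87.

\bibitem[RV]{RV} J. Rodriguez Hertz, C. V\'asquez, \emph{Structure of accessibility classes}, Discrete Contin. Dyn. Syst. 40 (2020).

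\bibitem[Su1]{Su1} H. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973), 171--188.

\bibitem[Su2]{Su2} H. Sussmann, \emph{Some properties of vector field systems that are not altered by small perturbations}, J. Differential Equations 20 (1976), 292--315.

\bibitem[Ul]{Ul} A. Ulliana, \emph{Two instances of chaos in deterministic and quantum dynamical systems}, dissertation, Universit\"at Z\"urich, 2026, arXiv:2607.26538.

\end{thebibliography}

\end{document}
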